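\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Sph}{\mathbb S}\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\kk}{\mathsf k}
\newcommand{\mup}{\mu_{\mathrm p}}\newcommand{\mub}{\mu_{\mathrm b}}
\newcommand{\mua}{\mu_{\mathrm a}}\newcommand{\fa}{f_{\mathrm a}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\dist}{dist}
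\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks[2]\emergencystretch=2em

\title[A singular anisotropic minimizer in dimension three]{A singular cone minimizing an anisotropic fractional perimeter in dimension three, for every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49Q05. Secondary 49Q20, 35R11}
\keywords{Anisotropic fractional perimeter, singular minimizers, nonlocal calibrations, convex cones}

\begin{document}

\begin{abstract}
For every $0<s<1$ we construct a smooth, positive, even anisotropy for which a cone with a singular vertex minimizes the fractional perimeter of order $s$ in $\R^3$. Entire minimizers in the plane are half-planes (Cinti--Serra--Valdinoci, {\it J.~Differential~Geom.}~2019), so three is the first dimension with a singular minimizing cone, at every order. For classical elliptic integrands the first such dimension is four (Almgren--Schoen--Simon, {\it Acta Math.}~1977; Morgan, {\it Math.~Ann.}~1991).
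\end{abstract}
\maketitle

\section{Introduction}
We construct, for each order $s\in(0,1)$, a smooth anisotropic fractional perimeter in $\R^3$ that has a singular minimizing cone.

\medskip

Let $a$ be a positive even function on $\Sph^{N-1}$ and put $\kk(z)=a(z/|z|)|z|^{-N-s}$. The associated perimeter of a measurable set $E$ in a ball $D$ is
\begin{equation}\label{eq:per}
 P(E;D)=\frac12\iint_{\R^{2N}\setminus(D^c\times D^c)}|\one_E(x)-\one_E(y)|\,\kk(x-y)\,dx\,dy .
\end{equation}
For constant $a$ this is the functional of Caffarelli, Roquejoffre and Savin~\cite{CRS}. Anisotropic kernels were introduced by Ludwig~\cite{Lud}, and their minimizers were studied by Cinti, Serra and Valdinoci~\cite{CSV}. These authors showed, for every $s$ and every $a\in C^2$, that nontrivial entire minimizers in the plane are half-planes. This extends the theorem of Savin and Valdinoci~\cite{SV} for constant $a$. In which dimension does this flatness first fail?

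\medskip

For the classical perimeter with a smooth elliptic integrand the answer is known. Almgren, Schoen and Simon~\cite{ASS} proved that minimizers in $\R^3$ are regular. Morgan~\cite{Mor} found an integrand for which the cone over the Clifford torus in $\R^4$ is minimizing. There is also an elementary obstruction to a classical singular cone with smooth link in $\R^3$: one principal curvature of a cone vanishes, and the equation forces the other to vanish too.

\medskip

For the isotropic fractional perimeter the picture depends on $s$. When $s$ is near one, minimizers are regular up to dimension seven, by Caffarelli and Valdinoci~\cite{CV}. The Simons cone in $\R^8$ is minimizing, as shown by Novaga and Paolini~\cite{NP} for $s$ near one and by del Pino and Wei~\cite{dPW} for all $s$. When $s$ is small, Palatucci~\cite{Pal} proved that one of the Lawson cones of D\'avila, del Pino and Wei~\cite{DDW} is minimizing in $\R^7$, while Tsiamis~\cite{Tsi} proved that minimizing cones in $\R^3$ are flat. The singular minimizers in these works thus begin in dimension seven for small orders, and in dimension eight for general orders. For general kernels fewer tools exist, because the monotonicity formula is not available; see~\cite{KT}.

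\medskip

We prove that in the class \eqref{eq:per} flatness fails as soon as the planar theorem allows. This holds even for orders close to one.

\begin{theorem}\label{th:main}
Let $0<s<1$. There are a positive even function $a\in C^\infty(\Sph^2)$, a closed convex cone $K\subset[0,\infty)^3$ with nonempty interior, and $c>0$, such that $\cC=K\cup(-K)$ satisfies
\[
 P(E;D)\ge P(\cC;D)+c\int_{E\triangle\cC}\frac{\dist(x,\partial\cC)}{|x|^{1+s}}\,dx
\]
for every ball $D\subset\R^3$ and every measurable $E$ equal to $\cC$ almost everywhere outside $D$. The boundary of $\cC$ is of class $C^1$ away from the origin.
\end{theorem}

The origin is singular, since two nappes meet there and the density of $\cC$ is at most $1/4$. The link has two components, and $\cC$ is the only minimizer with its exterior data.

\begin{corollary}\label{cor:N}
For every $N\ge3$ and $0<s<1$ there is a positive even $a\in C^\infty(\Sph^{N-1})$ for which \eqref{eq:per} has an entire minimizer whose singular set is a subspace of dimension $N-3$.
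\end{corollary}

Our anisotropy depends on $s$, and the ratio $\max a/\min a$ is very large. We make no claim about kernels that are powers of a norm.

\subsection*{Idea of the proof}
We use the nonlocal calibrations of Cabr\'e~\cite{Cab} and Pagliari~\cite{Pag}, and we follow the scheme of~\cite{Pal}. In that paper the cone is first placed in a family of quadrics, whose curvature can be integrated ray by ray but does not have the required sign. The defect is then paid by a gain that comes from pairing an inner sphere with an outer one, the outgoing contribution being larger than the incoming one.

Here the translates of $K$ replace the quadrics. Their curvature is a moment of chord lengths, and its defect is linear in the distance to the cone. To produce a gain we reverse the order of certain pairs of points at radii $r$ and $Mr$. A point gains an amount of order $M^{-1-s}$ from its outer partners. After one redistribution along the faces, it loses an amount of order $M^{-2}$ to its inner partners (Proposition~\ref{prop:gain}). The exponent $2$ is the dimension of the faces, and the gain wins because $s<1$. This is a form of the fractional Hardy inequality; compare~\cite{FS}.

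In~\cite{Pal} rotational symmetry and the limit $s\to0$ make the comparison explicit. We have neither, and instead choose the energy to suit the surface, as in \cite{Mor,MY}. The cone $K$ will be within $\eps$ of an octant, and the kernel will have a fixed mass within $\eps$ of the coordinate axes. The nearly flat faces then behave like crystalline facets~\cite{Tay}, and the gain per unit distance is of order $1/\eps$. A further part of the kernel makes the two nappes attract each other, strongly along the edges and weakly along the faces. It keeps the edges from being rounded off.

The cone itself is not explicit. We obtain it in Section~\ref{sec:cone} as a fixed point in a class of convex cones, by taking convex envelopes in the spirit of~\cite{ALL}; see \cite{CNR} for convexity under anisotropic fractional curvature. The main point is that a fixed point has no flat pieces. Section~\ref{sec:gain} proves the gain, and Section~\ref{sec:sign} extends the sign to points far from the cone and near its edges.

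\section{Reduction to a sign condition}\label{sec:red}
The order $s$ is fixed from now on. We write $\{i,j,k\}=\{1,2,3\}$, $e=(1,1,1)$ and $\bar x=(x_1+x_2+x_3)/3$. A point is \emph{ordered} if $1=x_1\ge x_2\ge x_3\ge-1$. Every nonzero point becomes ordered after a dilation, a permutation and possibly a change of sign.

There are two main parameters, a large $\Lambda$ and a small $\eps$, and $\eps$ is always chosen last. Constants $c,C$ depend only on $s$, while $c',C'$ may also depend on $\Lambda$. The symbol $o(1)$ refers to $\eps\to0$ with all other parameters fixed.

\subsection*{The calibration}
Let $\kk=\sum_\alpha\kk_\alpha$ be a finite sum of nonnegative even kernels. A \emph{calibration} of $\cC$ is a family of antisymmetric functions $\Phi_\alpha(x,y)$ with $|\Phi_\alpha|\le1$ and $\Phi_\alpha=1$ on $\cC\times\cC^c$. Only the pairs with $\kk_\alpha(x-y)>0$ matter. Its divergence and signed divergence are
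\[
 \cD(x)=\lim_{r\to0}\sum_\alpha\int_{|x-y|>r}\Phi_\alpha(x,y)\kk_\alpha(x-y)\,dy,
 \qquad \cS=(\one_{\cC^c}-\one_{\cC})\cD .
\]
We have $|\one_E(x)-\one_E(y)|\ge\Phi_\alpha(x,y)(\one_E(x)-\one_E(y))$, with equality when $E=\cC$. Integrate both relations over $|x-y|>r$, subtract, and use antisymmetry. A union of two convex sets has finite perimeter \eqref{eq:per} in balls. Hence, if the truncated divergences have a locally integrable majorant, letting $r\to0$ gives
\begin{equation}\label{eq:cal}
 P(E;D)-P(\cC;D)\ge\int_{E\triangle\cC}\cS\,dx .
\end{equation}
Our task is to find $\kk$, $\cC$ and a calibration with $\cS>0$.

\subsection*{The kernel}
A finite measure $\mu$ with compact support in $\R^3\setminus\{0\}$ defines an even kernel, homogeneous of degree $-3-s$, through
\begin{equation}\label{eq:lines}
 \int g(z)\kk_\mu(z)\,dz=\frac s2\int\!\!\int_\R g(t\theta)\frac{dt}{|t|^{1+s}}\,d\mu(\theta).
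\end{equation}
We add four such measures.

Fix smooth probability densities $\varrho_{\mathrm p},\varrho_{\mathrm b}$ on $\R^2$, each symmetric in its two variables. The first is supported in $[3,4]^2$. The second is supported in $[-\frac12,4]^2$ and positive on $[-\frac14,2]^2$. Let $\mup^i$ and $\mub^i$ be the corresponding laws of $\theta=e_i+\eps(\xi_1e_j+\xi_2e_k)$. We call $\mup=\sum_i\mup^i$ the pinning measure and $\mub=\sum_i\mub^i$ the balancing measure. Directions in their supports are called \emph{axial}.

Let $\beta_0=\int_{\{\xi_2<0\}}\varrho_{\mathrm b}$, and let $\beta_1$ be the normalized area of $\Sigma=\{\theta\in\Sph^2:\theta_2\ge\frac12,\ \theta_3\le-\frac12\}$. Set
\begin{equation}\label{eq:constants}
 \vartheta=\min\Big\{\frac{\beta_0}4,\frac{1-s}{48}\Big\},\qquad
 R=\Big(\frac{328}{\beta_1(1-s)}\Big)^{1/s},\qquad
 m_0=\frac{82}{\beta_1}\Lambda\eps^s .
\end{equation}
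The measure $\mu_0$ is uniform on $\Sph^2$ with mass $m_0$. The fourth, attractive measure is given by the next lemma, proved in the appendix.

\begin{lemma}\label{lem:mua}
For $\Lambda>\vartheta$ there are $0<\sigma\le(\vartheta/\Lambda)^{1/s}$ and a permutation invariant measure $\mua$ with the following properties. It has a smooth density with compact support in the open octant, on which $\theta_i\ge\sigma\theta_j$, and
\[
 \int\theta_1^s\,d\mua=\Lambda,\qquad \int\min(\theta_1,\theta_2)^s\,d\mua=\vartheta .
\]
For some $\tau\in(\sigma,2\sigma)$, the smooth function $\varphi(r)=\int\min(\theta_1,\theta_2/r)^s\,d\mua$ satisfies
\begin{equation}\label{eq:phi}
 \varphi''\le0\quad\text{on }(0,\tau],\qquad
 \varphi''+(1+s)\varphi'/r<0\quad\text{on }[\tau,1].
\end{equation}
\end{lemma}
Note that $\varphi=\Lambda$ on $(0,\sigma]$ and $\vartheta\le\varphi\le\Lambda$ on $(0,1]$. We take
\[
 \mu=\mup+\lambda\mub+\mua+\mu_0,\qquad \kk=\kk_\mu ,
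\]
where $\lambda\in[0,1]$ will be found together with the cone. Each of the four kernels is smooth off the origin, and $\kk_{\mu_0}$ is positive. So $\kk$ has the form required in Theorem~\ref{th:main}.

\subsection*{The admissible cones}
Let $\cO$ be the cone on which $x_k\ge0$ and $x_j+x_k\ge20\eps x_i$ for all $i,j,k$. Let $B_i$ be the cone over the disc
\[
 x_i=1,\qquad |(x_j,x_k)-(R+1)\eps(1,1)|\le R\eps .
\]
Let $B\subset\cO$ be the convex cone generated by $B_1,B_2,B_3$ and the permutations of $p=(1,1,0)$. We denote by $\cK$ the class of closed, convex, permutation invariant cones $K$ with $B\subset K\subset\cO$. Since $B$ contains the permutations of $g=(1,(R+1)\eps,\eps)$, every $K\in\cK$ satisfies
\begin{equation}\label{eq:hex}
 \{x:\ x_k\ge\eps(x_i+x_j),\ \ x_j+x_k\ge(R+2)\eps x_i\ \text{ for all }i,j,k\}\subset K .
\end{equation}
In particular $0\le x_3\le C\eps$ at ordered points of $\partial K$, and $\supp\mua$ lies in the interior of $K$. The open convex cone
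\[
 V=\{x:\ x_j+x_k>9\eps x_i\ \text{ for all }i,j,k\}
\]
contains $K\setminus\{0\}$, and neither $V$ nor $-V$ contains an axial direction. Therefore \emph{no axial line meets both $V$ and $-V$}.

\subsection*{Curvature along lines}
For $x\in\partial K\setminus\{0\}$ let $\ell(x,\theta)$ be the length of the interval $\{t:x+t\theta\in K\}$. It is infinite for $\theta\in\pm K$. By \eqref{eq:lines}, the nonlocal curvature of $K\cup(-K)$ at $x$ is $H(x)-f(x)$, where
\[
 H(x)=\int\ell(x,\theta)^{-s}\,d\mu(\theta),\qquad f(x)=2\int_{-K}\kk(x-y)\,dy .
\]
Let $H_0$ be the part of $H$ due to $\mu_0$, and $\fa,f_0$ the parts of $f$ due to $\mua,\mu_0$. On $K$ the axial directions do not contribute to $f$, so $f=\fa+f_0$ there.

If $-K$ is replaced by the negative octant, $\fa(x)$ becomes $\int\min_i(\theta_i/x_i)^s\,d\mua$. This equals $x_1^{-s}\varphi(x_2/x_1)$ when $x_3\le\sigma x_1$. The two cones differ in $B_r$ by a volume at most $C\eps r^3$. Thus, near ordered points of $\partial K$,
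\begin{equation}\label{eq:f}
 \|\fa-x_1^{-s}\varphi(x_2/x_1)\|_{C^2}\le C'\eps,\qquad \|f_0\|_{C^2}\le Cm_0 .
\end{equation}
Observe that $\eps=o(m_0)$, because $s<1$.

\section{A stationary cone near the octant}\label{sec:cone}
For $0<\varkappa\le\eps$ we use the regularized curvature
\[
 H_\varkappa(x)=\int\big(\ell(x,\theta)+\varkappa\bar x\big)^{-s}\,d\mu(\theta).
\]
It is continuous in $(\lambda,K,x)$ for $x\in\partial K\setminus\{0\}$. Indeed, $\ell$ is continuous at $(K,x)$ unless $\theta\in\pm\partial K$ or $\theta$ is parallel to a flat piece of $\partial K$ containing $x$, and these directions form a null set. In this section $\Lambda$ is large in terms of $s$, and $\eps$ is small in terms of $\Lambda$.

\subsection*{Barriers}
\begin{lemma}\label{lem:bar}
Let $K\in\cK$, $\lambda\in[0,1]$ and $x\in\partial K\setminus\{0\}$.
\begin{enumerate}
\item[(i)] If $x_j+x_k=20\eps x_i$, then $H_\varkappa(x)>f(x)$.
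\item[(ii)] If $x\in B_i$, then $H_\varkappa(x)<f(x)$.
\item[(iii)] If $\lambda=1$, then $H_\varkappa(p)>f(p)$.
\item[(iv)] If $H_\varkappa\ge f$ on all of $\partial K\setminus\{0\}$, then $\lambda\ge c$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) and (ii) take $i=1$ and $x_1=1$, so that $f(x)=\Lambda+o(1)$. Since $K$ lies in the octant,
\begin{equation}\label{eq:cut}
 \ell(x,\theta)\le2(x_2+x_3)\qquad(\theta\in\Sigma).
\end{equation}
In case (i) this gives $H_\varkappa(x)\ge\beta_1m_0(41\eps)^{-s}\ge2\Lambda$.

In case (ii), $B_1$ contains a ball of radius $R\eps/2$ tangent at $x$. By \eqref{eq:constants}, $H_0(x)\le m_0(R\eps)^{-s}/(1-s)=\Lambda/4$. Dividing $x_2$ and $x_3$ by $\eps$ makes $B_1$, $\mup^1$ and $\mub^1$ independent of $\eps$. These two measures therefore contribute at most $C$. For an axial direction near $e_2$, the point $x+\theta$ is within $C\eps$ of $p$, and its third coordinate is at least $\eps/2$. It is then a nonnegative combination of $p$, $e$ and one of $g$, $(g_2,g_1,g_3)$, so $\ell(x,\theta)\ge1$. Directions near $e_3$ are treated in the same way. Hence $H_\varkappa(x)\le\Lambda/4+C<f(x)$.

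For (iii), an axial direction near $e_1$ with $\theta_3<0$ has $\ell(p,\theta)\le1$. So $H_\varkappa(p)\ge\beta_0/2\ge2\vartheta$, whereas $f(p)=\vartheta+o(1)$.

For (iv) consider the arc of ordered boundary points with $x_2\ge1/2$. There $f\ge\vartheta-o(1)$. By \eqref{eq:hex}, $x+(c/\eps)\theta\in K$ for every $\theta\in\supp\mup$, so $\mup$ contributes $o(1)$ to $H$. By Lemma~\ref{lem:chord}, the mean of $H$ on this arc is at most $C\lambda+o(1)$.
\end{proof}

\subsection*{Flat pieces}
On a face of the exact octant, every chord ends on one of the two adjacent faces. As a result the curvature is convex, and the attraction is concave, in the variables $x_1^{-s},x_2^{-s}$. The next lemma is a stable form of this observation.

\begin{lemma}\label{lem:flat}
Let $K\in\cK$ and $\lambda\in[0,1]$. The restriction of $H_\varkappa/f$ to a two-dimensional face of $K$ has no local maximum of value $\Theta\ge1$ at a relative interior point.
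\end{lemma}
\begin{proof}
Suppose that $x$ is such a point, and that it is ordered. Let $\Pi$ be the plane of the face and $\dot x\in\Pi$ a unit vector with $\dot x_1=0$. The basis $x,\dot x,e$ is uniformly nondegenerate.

\emph{The differential inequality.}
For almost every $\theta\notin\pm K$, the chord from $x$ crosses the interior of $K$ and ends at a point with a unique supporting plane $\{\psi=0\}$. Normalize the linear form $\psi$ so that $\psi\ge0$ on $K$ and $|\psi(\theta)|=1$. Then $\ell(\cdot,\theta)\le\psi$ on the face, with equality at $x$. Write $\theta=\theta_\Pi+me$ with $\theta_\Pi\in\Pi$. The chord runs forward if $m>0$ and backward if $m<0$. Since $\psi(e)\ge0$,
\begin{equation}\label{eq:psi}
 \psi(\theta_\Pi)\le-1\ \text{ for a forward chord},\qquad
 \psi(\theta_\Pi)\ge1\ \text{ for a backward chord}.
\end{equation}
Put $L=\ell(x,\theta)+\varkappa\bar x$ and $v=(\psi(\dot x)+\varkappa\,\overline{\dot x})/L$. By \eqref{eq:psi}, $\psi(x)+|\psi(\dot x)|\ge c$. Hence
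\begin{equation}\label{eq:short}
 |v|\ge c/L\qquad\text{whenever }L\le c .
\end{equation}
Let $\phi(r)=f(x+r\dot x)$. For small $|r|$ we have $1+vr>0$, so $v$ is bounded, and
\[
 \int L^{-s}(1+vr)^{-s}\,d\mu\le H_\varkappa(x+r\dot x)\le\Theta\phi(r).
\]
Equality holds at $r=0$. Comparing first and second derivatives gives, for every real $b$,
\begin{equation}\label{eq:second}
 s(1+s)\int L^{-s}v(v-b)\,d\mu\le\Theta\big(\phi''(0)+(1+s)b\phi'(0)\big).
\end{equation}

\emph{The case $x_2\le\tau$.}
Take $b=0$ and set $I=\int L^{-s}v^2\,d\mu$. By \eqref{eq:phi} and \eqref{eq:f}, $\phi''(0)\le Cm_0$ and $\phi(0)\ge\vartheta/2$. The directions with $L<\infty$ have mass at most $7$, so \eqref{eq:short} gives $\Theta\le C(1+I)$. Thus \eqref{eq:second} yields $I\le Cm_0(1+I)$, and so $I\le Cm_0$. On the other hand $x_2\ge10\eps$, and \eqref{eq:cut} gives $L\le5x_2$ on $\Sigma$. By \eqref{eq:short}, $I\ge cm_0\tau^{-2}$. This is impossible for large $\Lambda$, since $\tau\le2(\vartheta/\Lambda)^{1/s}$.

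\emph{The case $x_2\ge\tau$.}
By \eqref{eq:hex}, $\Pi$ makes an angle at most $C'\eps$ with $\{x_3=0\}$, and we may take $\dot x=e_2+o(1)$. Choose $b=1/x_2$. By \eqref{eq:phi} and \eqref{eq:f}, the right side of \eqref{eq:second} is at most $-c'$. We show that the left side is at least $-o(1)$.

Only directions with $0<v<b$ contribute negatively, and for them $L\ge c'$ by \eqref{eq:short}. The measure $\mu_0$ has mass $o(1)$. Axial directions near $e_3$ have $L\ge c'/\eps$ by \eqref{eq:hex}. For an axial direction near $e_2$ we have $\theta_\Pi=\dot x+o(1)$, so $\psi(\theta_\Pi)/L=v+o(1)$. A backward chord has $\ell\le x_2$. Thus \eqref{eq:psi} forces $v\le o(1)$ or $v\ge b-o(1)$. For an axial direction near $e_1$ we have $\theta_\Pi=x-x_2\dot x+o(1)$, so $\psi(\theta_\Pi)/L=1-x_2v+o(1)$. A backward chord has $\ell\le1$, and the same alternative follows. In both cases $v(v-b)\ge-o(1)$.
\end{proof}

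\subsection*{The fixed point}
\begin{proposition}\label{prop:cone}
There are $K\in\cK$ and $\lambda\in[c,1]$ such that $H\le f$ on $\partial K\setminus\{0\}$, with equality almost everywhere. The boundary of $K$ is $C^1$ away from the origin.
\end{proposition}
\begin{proof}
Write a cone of $\cK$ as $\{z+te:z\in e^\perp,\ t\ge u(z)\}$. This identifies $\cK$ with the convex, positively homogeneous, permutation invariant functions satisfying $u_\cO\le u\le u_B$. They form a compact convex subset of the continuous functions on the unit circle of $e^\perp$.

Fix $\varkappa$. The equation $H_\varkappa(p)=f(p)$ is affine in $\lambda$ with positive slope. Let $\lambda(u)$ be the point of $[0,1]$ nearest to its solution. By Lemma~\ref{lem:bar}(iii), $H_\varkappa(p)\ge f(p)$ for this choice, with equality if $\lambda(u)>0$. Define
\[
 W(z)=|z|^{1+s}(H_\varkappa-f)(z+u(z)e),\qquad
 \tilde u=\max\{u_\cO,\min\{u+W,u_B\}\}.
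\]
The map that sends $u$ to the convex envelope of $\tilde u$ is continuous from $\cK$ to itself. By Schauder's theorem it has a fixed point $u$, with cone $K$.

We claim that $W\ge0$. Where $u>u_\cO$ this follows from $\tilde u\ge u$. On the short faces of $\cO$ it follows from Lemma~\ref{lem:bar}(i). Suppose that $H_\varkappa<f$ at a point $(x_1,x_2,0)$ of $K$. The same holds at $(x_2,x_1,0)$, while $H_\varkappa\ge f$ at the midpoint of these two points, which is a multiple of $p$. This contradicts Lemma~\ref{lem:flat}, and the claim follows. By Lemma~\ref{lem:bar}(iv), $\lambda\ge c$, and so $H_\varkappa(p)=f(p)$.

On an extreme ray of $K$ we have $u=\tilde u$, hence $W=0$ or $u=u_B$. In the second case the ray is extreme for $B$. Lemma~\ref{lem:bar}(ii) excludes the rays of $B_i$, so it passes through a permutation of $p$, and again $W=0$. Thus $H_\varkappa/f=1$ on the extreme rays. On a two-dimensional face this ratio would attain an interior maximum of value at least one. By Lemma~\ref{lem:flat} there are no such faces, and $H_\varkappa=f$ everywhere.

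Now let $\varkappa\to0$ along a sequence for which the cones and the values of $\lambda$ converge. For each $z$ the chord lengths converge for almost every $\theta$. Fatou's lemma gives $H\le f$ everywhere. By Lemma~\ref{lem:chord} the integrands are uniformly integrable in $(z,\theta)$, so $H=f$ almost everywhere. At a point with two supporting planes, $\ell$ would vanish on an open set of directions and $H_0$ would be infinite. Hence the boundary is $C^1$ off the origin.
\end{proof}

\section{Translated cones and the gain between two radii}\label{sec:gain}
Let $K,\lambda$ be given by Proposition~\ref{prop:cone}, and let $\cC=K\cup(-K)$. Set
\[
 F^+(x)=\max\{t:x-te\in K\},\qquad F^-(x)=F^+(-x),\qquad F=\max\{F^+,F^-\}.
\]
The function $F^+$ is concave, Lipschitz and homogeneous of degree one. By \eqref{eq:hex},
\begin{equation}\label{eq:F}
 \min_ix_i-C\eps|x|\le F^+(x)\le\min_ix_i .
\end{equation}
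We have $\cC=\{F\ge0\}$, and $|F|$ is comparable to the distance from $\partial\cC$. We shall use
\[
 \delta(x)=\frac{|F(x)|}{|x|},\qquad w(x)=\min\Big\{1,\frac{\delta(x)}\eps\Big\}|x|^{-s},\qquad
 \pi x=x-F^+(x)e,\qquad x^\sharp=x+F^+(x)e .
\]
Put $\delta_0=1/20$. All statements are for almost every $x$, so that $H(\pi x)=f(\pi x)$. We write them for the side $F^+\ge F^-$. The other side is treated by exchanging $x$ and $-x$.

\subsection*{The initial calibration}
We choose one function $\Phi$ for each of the four measures.

For $\mup$ and $\mub$, take $\Phi(x,y)=\sgn(F^+(x)-F^+(y))$ if the line through $x,y$ meets $V$, and use $F^-$ otherwise. This is admissible because no axial line meets both $V$ and $-V$. By concavity,
\begin{equation}\label{eq:concave}
 \Phi(x,x+t\theta)+\Phi(x,x-t\theta)\ge0 .
\end{equation}
Thus every axial line contributes a nonnegative amount to $\cD(x)$. If the line meets $V$, that amount is $\ell(\pi x,\theta)^{-s}$.

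For $\mu_0$, take $\Phi(x,y)=\sgn(F(x)-F(y))$. The superlevel set through $x$ is the union of a translate of $K$ and a translate of $-K$. So the contribution $\cD_0$ of $\mu_0$ satisfies
\begin{equation}\label{eq:D0}
 \cD_0(x)\ge H_0(\pi x)-f_0(x^\sharp),\qquad\text{with equality if }x\in K .
\end{equation}

For $\mua$, use the same formula unless both points lie outside $\cC$. Its contribution is then $\cD_{\mathrm a}(x)=-\fa(x^\sharp)$ in $K$. A line with direction $\theta\in\supp\mua$ meets $\cC^c$ in an interval, of length $\gamma$ in the parameter $t$. Identify that interval with $(0,1)$, and put
\[
 g_z(r)=\max\Big\{\frac{z-r}z,\frac{r-z}{1-z}\Big\},\qquad \frac13\le z\le\frac23 .
\]
On the interval let $\Phi(x,y)$ be the mean over $z$ of $\sgn(g_z(x)-g_z(y))$. The line then contributes the mean of $-(\gamma g_z(x))^{-s}$. The mean of $g_z^{-s}$ is at most $6/(1-s)$. Since $K$ lies in the octant, $\gamma\ge\max_i|x_i|/\theta_i$. By Lemma~\ref{lem:mua} and \eqref{eq:constants}, every ordered $x\notin\cC$ satisfies
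\begin{equation}\label{eq:Da}
 \cD_{\mathrm a}(x)\ge-\min\big\{C\Lambda,\ \tfrac18|x_2|^{-s}\big\}.
\end{equation}
Moreover $\gamma$ is $C'$-Lipschitz in $x$, $\gamma\ge c'|x|$, and $g_z(x)\ge1-C'\delta(x)$. Since $\fa(\pi x)=\int\gamma(\pi x,\theta)^{-s}d\mua$, it follows that
\begin{equation}\label{eq:Danear}
 \cD_{\mathrm a}(x)\ge-\fa(\pi x)-C'\delta|x|^{-s}\qquad(x\notin\cC,\ \delta\le\delta_0).
\end{equation}

For $\delta\le\delta_0$, the values of $\fa$ and $f_0$ at $\pi x$ and at $x^\sharp$ differ by at most $C'\delta|x|^{-s}$. Adding the four contributions and using $H(\pi x)=f(\pi x)$, we find the defect
\begin{equation}\label{eq:defect}
 \cS(x)\ge-C'\delta|x|^{-s}\qquad(x\in V,\ \delta\le\delta_0).
\end{equation}

\subsection*{Transfers}
Let $x,y$ be a pair with $x,y\in\cC$ and $\Phi(x,y)=1$, or with $x,y\notin\cC$ and $\Phi(x,y)=-1$. To \emph{transfer} a fraction $\phi(x,y)\in[0,1]$ from $x$ to $y$ means to multiply both $\Phi(x,y)$ and $\Phi(y,x)$ by $1-2\phi(x,y)$. The result is still a calibration. If $\kk_\alpha$ is the kernel concerned, $\cS(x)$ changes by
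\[
 2\int\phi(x,y)\kk_\alpha(x-y)\,dy-2\int\phi(y,x)\kk_\alpha(x-y)\,dy .
\]
We call these two terms the outflow and the inflow at $x$. A pair can be used in only one direction, so transfers with disjoint sets of starting points do not interfere.

\begin{proposition}\label{prop:gain}
Let $\Omega=\{x\in V\cup(-V):\delta(x)\le\delta_0\}$. There is a transfer for $\lambda\mub$, starting from $\Omega$, that increases $\cS$ on $\Omega$ by at least $c_1w$, where $c_1>0$ depends only on $s$. Its inflow is at most $\frac18|x|^{-s}$ everywhere.
\end{proposition}
\begin{proof}
Let $x\in\Omega\cap V$, and label the coordinates so that $x_1\ge x_2\ge x_3$. Then $x_1-x_3\ge c|x|$. We transfer from $x$ to the points $y=x+t\theta$ such that
\begin{equation}\label{eq:window}
 \theta\in\supp\mub^2,\qquad t>0,\qquad \tfrac12<F^+(y)/F^+(x)<1 .
\end{equation}
These pairs are admissible on both sides of $\partial K$. Let $1\ll M_0\ll\Gamma\ll M$ be constants, and let $Z$ be the set of points $x$ within distance $3|x|/M$ of a coordinate axis. A \emph{long} transfer uses the fraction $1$ for $M|x|\le t\le2M|x|$. A \emph{short} transfer starts only from $Z$, and uses the fraction $\Gamma/M$ for $M_0|x|\le t\le2M_0|x|$. In the estimates below, $c$ and $C$ do not depend on $\Gamma$ or $M$.

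\emph{Outflow.}
Let $M_0|x|\le t\le2M|x|$ and $\theta=e_2+\eps(\xi_1e_1+\xi_2e_3)$ with $0\le\xi_1\le1$. The difference $F^+(x+t\theta)-F^+(x)$ is $C\eps t$-Lipschitz in $\xi_2$. At $\xi_2=-1/4$ it is at most $-\eps t/4+C\eps|x|$, by \eqref{eq:F}. We fix $M_0$ large, so that this is below $-\eps t/8$. At $\xi_2=2$ the point $x+t\theta-(x_3+\eps t/2)e$ belongs to the set in \eqref{eq:hex}, so the difference is at least $\eps t/2$.

Condition \eqref{eq:window} asks the difference to lie in an interval of length $|F(x)|/2$ with one endpoint at zero. Hence it holds on a set of directions of measure at least $c\min\{1,|F(x)|/(\eps t)\}$. Integrating in $t$, we get
\begin{equation}\label{eq:out}
 \text{long outflow}\ge c\lambda M^{-1-s}w\ \text{ on }\Omega,\qquad
 \text{short outflow}\ge c\lambda\Gamma M^{-1}w\ \text{ on }\Omega\cap Z .
\end{equation}

\emph{Inflow.}
Fix $y$, and consider the points $x$ that transfer to $y$ along directions near $e_i$. For them $|x-y|$ is comparable to $|y|$, and the kernel is at most $C\lambda\eps^{-2}|y|^{-3-s}$. We also have $|x_i|\le3|y|/M$. For a long transfer this holds because $|x|$ is small. For a short one it holds because $x$ is close to a different axis. These points therefore lie in a box with sides $C|y|/M$, $C\eps|y|$ and $C\eps|y|$.

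The projection of the box along $e$ has area at most $C\eps|y|^2/M$. The function $F^+$ has slope one in the direction $e$. By \eqref{eq:window}, each line parallel to $e$ carries such points on a length at most $C\min\{\eps|y|,|F(y)|\}$. Consequently
\begin{equation}\label{eq:in}
 \text{long inflow}\le C\lambda M^{-1}w\,\one_Z,\qquad
 \text{short inflow}\le C\lambda\Gamma M^{-2}w .
\end{equation}
The factor $\one_Z$ appears because every long transfer ends in $Z$.

Choose $\Gamma$ so that the short outflow pays for the long inflow. Since $1+s<2$, we can then choose $M$ so that half of the long outflow pays for the short inflow, and so that the total inflow is at most $w/8$. The other half of the long outflow is at least $c_1w$, because $\lambda\ge c$.
\end{proof}

\section{The sign on the two sides of the cone}\label{sec:sign}
We start from the calibration obtained after the transfers of Proposition~\ref{prop:gain}. It remains to correct it away from the faces. The corrections inside and outside $\cC$ concern different pairs of points, so they can be made independently.

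Let $\delta_1\le\delta_0/10$ be small, let $n$ be large, and put $\delta_2=\exp(-n)\delta_1$. Let $\chi(r)$ be zero for $r\le\delta_2$, one for $r\ge\delta_1$, and affine in $\log r$ in between. We call a term \emph{negligible} if its absolute value is at most
\[
 \big(C'\delta_1+C/n+o(1)\big)\,w .
\]
For instance, $C'\min\{\delta,\delta_1\}|x|^{-s}$ is negligible. So is $(C/n+o(1))|x|^{-s}$ on the set $\{\delta\ge\delta_2/2\}$.

Given antisymmetric functions $\Phi^1,\Phi^2$ bounded by one, and a function $\zeta$ with values in $[0,1]$, we shall form
\begin{equation}\label{eq:mix}
 \Phi=\Phi^1+\min\{\zeta(x),\zeta(y)\}(\Phi^2-\Phi^1).
\end{equation}
Its divergence is $(1-\zeta(x))\cD^1(x)+\zeta(x)\cD^2(x)$, up to an error. The error vanishes if $\zeta(x)=0$, and is otherwise at most
\begin{equation}\label{eq:error}
 2\int_{\{y:\,\Phi^1(x,y)\ne\Phi^2(x,y)\}}|\zeta(x)-\zeta(y)|\,\kk_\alpha(x-y)\,dy .
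\end{equation}
To bound it we use $\int_\R\big|\log(|x+t\theta|/|x|)\big|\,|t|^{-1-s}dt\le C|x|^{-s}$, valid for axial $\theta$.

\subsection*{Inside the cone}
\begin{proposition}\label{prop:inside}
The calibration can be modified on $\cC\times\cC$ so that $\cS\ge c'w$ in $\cC$, up to a negligible term.
\end{proposition}
\begin{proof}
Take $\zeta=\chi(\delta)$ in $\cC$ and $\zeta=0$ outside. We apply \eqref{eq:mix} to $\mup$, $\mub$ and $\mu_0$, with $\Phi^1$ the present calibration and $\Phi^2=\Phi^1$ off $\cC\times\cC$. On $\cC\times\cC$ let $\Phi^2=0$ for $\mu_0$, and let $\Phi^2=\sgn(|x_i|-|y_i|)$ for axial directions near $e_i$.

Suppose that $x\in K$ and $\delta(x)\ge\delta_2$. For $\mu_0$, both $\cD^2(x)$ and \eqref{eq:error} are at most $Cm_0\delta_2^{-1}|x|^{-s}$, which is negligible. For an axial direction, concavity and \eqref{eq:F} give
\begin{equation}\label{eq:drift}
 F^+(y+t\theta)\ge F^+(y)-C\eps t\qquad(t\ge0).
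\end{equation}
The line contributes $b^{-s}$ to $\cD^2(x)$, where $b$ is the time at which the forward ray leaves $K$. By \eqref{eq:drift}, $b\ge c\delta_2|x|/\eps$, so this is negligible too.

On an axial line, $\Phi^1$ and $\Phi^2$ differ only for pairs in which the forward point does not have the larger value of $F^+$. For such a pair $x$, $y=x+t\theta$, \eqref{eq:drift} gives $|F(y)-F(x)|\le C\eps|t|$. When $|t|\le\eps^{-1/2}|x|$ it follows that
\[
 |\zeta(x)-\zeta(y)|\le\frac1n\Big|\log\frac{|y|}{|x|}\Big|+\frac{C\eps|t|}{\delta_2|x|}.
\]
Larger values of $|t|$ have weight $o(1)|x|^{-s}$. Thus \eqref{eq:error} is negligible.

Up to negligible terms we have obtained
\[
 \cS(x)\ge(1-\zeta)\big(c_1w-H(\pi x)+f_0(x^\sharp)\big)+\fa(x^\sharp).
\]
Where $\zeta<1$ we have $\delta<\delta_1$, and $H(\pi x)=f(\pi x)$ differs from $f(x^\sharp)$ by a negligible term. So the right side is $(1-\zeta)c_1w+\zeta\fa(x^\sharp)$, again up to a negligible term. Finally, $\fa(x^\sharp)\ge c'|x|^{-s}$.
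\end{proof}

\subsection*{Outside the cone}
We divide the ordered points of $\cC^c$ into four zones:
\begin{align*}
 &\text{far:} && x_3\le-4\delta_1;
 &&\text{face:} && x_3>-4\delta_1,\ \ x\in V;\\
 &\text{wedge:} && -4\delta_1<x_3\le-\eps,\ \ x\notin V;
 &&\text{edge:} && x_3>-\eps,\ \ x\notin V .
\end{align*}
The zones, and the constructions below, are extended by dilations, permutations and the change of sign. In the last three zones $\delta\le5\delta_1$, and in the last two $x_2+x_3\le9\eps$.

\begin{proposition}\label{prop:outside}
If $\Lambda$ is large enough, the calibration can be modified on $\cC^c\times\cC^c$ so that $\cS\ge cw$ in $\cC^c$, up to a negligible term.
\end{proposition}
\begin{proof}
We make four modifications and then check the sign in each zone.

\emph{The isotropic part.}
For $\mu_0$ apply \eqref{eq:mix} with $\Phi^2=0$ on $\cC^c\times\cC^c$ and $\Phi^2=\Phi^1$ elsewhere. Take for $\zeta$ a Lipschitz function of $\delta$ on $\cC^c$, equal to zero for $\delta\le\delta_0/2$ and to one for $\delta\ge\delta_0$. Nothing changes in the last three zones. By \eqref{eq:D0}, we now have $\cD_0\ge-Cm_0|x|^{-s}$ throughout $\cC^c$.

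\emph{Lines that avoid both octants.}
Consider a line with direction $\theta\in\supp\mup^i$, and let $z$ be its point with $z_i=0$. Put $m=\min\{|z_j|,|z_k|\}$ if $z_jz_k<0$, and $m=0$ otherwise. On this line set $\zeta_\theta(x)=\chi(m/|x|)$. The coordinates $x_j,x_k$ are within $4\eps|x|$ of $z_j,z_k$. So $\zeta_\theta(x)>0$ implies $x\notin\cC$ and $\delta(x)\ge\delta_2/2$.

Apply \eqref{eq:mix} on the line with $\Phi^2=\sgn(|y_i|-|x_i|)$, whose divergence there is $(2|x_i|)^{-s}$. The error is at most $C|x|^{-s}/n$, and so is negligible. The previous contribution $h\ge0$ of the line becomes
\begin{equation}\label{eq:pin}
 (1-\zeta_\theta(x))\,h+\zeta_\theta(x)(2|x_i|)^{-s}.
\end{equation}

\emph{A transfer from the wedge.}
Let $x$ be an ordered point of the wedge, so that $|x_2|\le10|x_3|$. Fix $t_0\le1/20$, and consider the points $y=x+t\theta$ with $\theta\in\supp\mub^2$ and $t_0\le|t|\le2t_0$. They satisfy $y_3\le x_3/2<0<y_1$, so $y\notin\cC$ and $\delta(y)\ge c|x_3|$. We transfer the full amount from $x$ to $y$ whenever the initial value of $\Phi(x,y)$ is $-1$.

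By \eqref{eq:concave}, before inflows are subtracted, $\lambda\mub$ now contributes at least $\lambda(1-2^{-s})t_0^{-s}$ at $x$. We choose $t_0$, depending on $\Lambda$, so that this exceeds the constant $C\Lambda$ of \eqref{eq:Da} by $2$. On a given line through a point $y$ of unit size, the starting points occupy a length at most $C\min\{\delta(y),\delta_1\}$. The inflow of this transfer is therefore negligible.

\emph{A transfer from the edge.}
Let $x$ be an ordered point of the edge zone. Then $|x_2|,|x_3|\le10\eps$, and $K\subset\cO$ gives $F(x)\le-5\eps$. For a constant $Q\ge R+4$, consider the box
\[
 |y_1-1|\le Q\eps,\qquad Q\eps\le y_2\le2Q\eps,\qquad-2\eps\le y_3\le-\eps .
\]
It lies in the face zone. On it $w\ge c$, and $F\ge-4\eps$ by \eqref{eq:hex}. We may thus transfer a constant fraction $\phi$ from $x$ to the box, using $\mu_0$.

The distance $|x-y|$ is comparable to $Q\eps$, and the box has volume $2Q^2\eps^3$. A given $y$ receives from a set of volume at most $CQ\eps^3$. Since $m_0$ is a fixed multiple of $\Lambda\eps^s$,
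\[
 \text{outflow}\ge c\phi\Lambda Q^{-1-s},\qquad\text{inflow}\le C\phi\Lambda Q^{-2-s}.
\]
Let $H^1$ be the part of $H$ due to $\mup^1+\lambda\mub^1$. By \eqref{eq:F} and Lemma~\ref{lem:edge}, $H^1(\pi x)\le C_*$, where $C_*$ depends only on $s$. Take $\phi=C_2Q^{1+s}/\Lambda$, with $C_2$ such that the outflow is at least $C_*+2$. Then choose $Q$ so that the inflow is at most $c_1w/2$. Finally take $\Lambda$ so large that $\phi\le1$.

\emph{The four zones.}
Let $x$ be ordered. We omit negligible terms.

In the far zone, $\zeta_\theta(x)=1$ for all $\theta\in\supp\mup^2$. By \eqref{eq:pin}, these directions contribute $(2|x_2|)^{-s}\ge\frac12|x_2|^{-s}$. The other axial contributions are nonnegative, apart from the inflow of Proposition~\ref{prop:gain}. Together with \eqref{eq:Da} this gives
\[
 \cS(x)\ge\tfrac12|x_2|^{-s}-\tfrac18|x_2|^{-s}-\tfrac18|x|^{-s}\ge\tfrac14|x|^{-s}.
\]

In the face zone, \eqref{eq:defect}, Proposition~\ref{prop:gain} and the bound for the inflow from the edge give $\cS\ge c_1w/2$, before \eqref{eq:pin} is taken into account. Let $\zeta_*$ be the minimum of $\zeta_\theta(x)$ over $\supp\mup^2$. We have $m\le(-x_3)_++4\eps$ for every pinning line through $x$, and $m\ge-x_3-4\eps$ for those near $e_2$. Hence $\zeta_\theta(x)\le\zeta_*+o(1)$ for all $\theta\in\supp\mup$. Also $x_2>0$. So \eqref{eq:pin} changes $\cS(x)$ by at least $\zeta_*\big((2x_2)^{-s}-H(\pi x)\big)$, up to a negligible term. This quantity is nonnegative, since $(\pi x)_1,(\pi x)_2\ge x_2$ and therefore
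\[
 H(\pi x)=f(\pi x)\le\vartheta x_2^{-s}+o(1).
\]

In the wedge, the pinning contributions are nonnegative. The choice of $t_0$ and \eqref{eq:Da} give $\cS(x)\ge1$.

In the edge zone every $\zeta_\theta(x)$ vanishes. The axial lines through $x$ near $e_2$ and $e_3$ meet $V$, so they contribute their full share of $H(\pi x)$. Those near $e_1$ contribute a nonnegative amount. By \eqref{eq:D0} and \eqref{eq:Danear}, the initial calibration has $\cS(x)\ge-H^1(\pi x)\ge-C_*$. After the transfers, $\cS(x)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $\Lambda$ as required in Section~\ref{sec:cone} and Proposition~\ref{prop:outside}. Then choose $\delta_1$ small, $n$ large, and finally $\eps$ small. The negligible terms in Propositions~\ref{prop:inside} and~\ref{prop:outside} are absorbed, and $\cS\ge c'w$ almost everywhere.

We check the majorant needed in \eqref{eq:cal}. The truncated curvature of a convex set lies between zero and its full curvature. By Proposition~\ref{prop:cone}, the curvature of a translate of $\pm K$ through $x$ is at most $C'\dist(x,\R e)^{-s}$. The functions $\Phi^2$ add at most a multiple of $\sum_i|x_i|^{-s}$. The attractive terms, the transfers and the errors \eqref{eq:error} are bounded by a multiple of $|x|^{-s}$, with a constant that may depend on all the parameters. These bounds do not depend on the truncation and are locally integrable. Since $w\ge c\dist(x,\partial\cC)|x|^{-1-s}$, inequality \eqref{eq:cal} proves the theorem.
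\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:N}]
Let $N\ge4$, and write $\kk=\kk_1+b|z|^{-3-s}$ with $b>0$ and $\kk_1>0$. Choose $\eta\in C_c^\infty(\R^{N-3})$ even and nonnegative, with integral one. On $\R^3\times\R^{N-3}$ put
\[
 \tilde\kk(z,z')=\kk_1(z)|z|^{3-N}\eta(z'/|z|)+\tilde b\,|(z,z')|^{-N-s},
\]
with $\tilde b$ such that $\int\tilde\kk(z,z')\,dz'=\kk(z)$. This kernel is even, positive, smooth and homogeneous of degree $-N-s$. Regard $\sum_\alpha\Phi_\alpha\kk_\alpha/\kk$ as a function of the first three coordinates of each point. It calibrates $\cC\times\R^{N-3}$ for $\tilde\kk$. If we truncate to $|z|>r$, its divergences are those already computed. Hence \eqref{eq:cal} applies, and $\cC\times\R^{N-3}$ is a minimizer with singular set $\{0\}\times\R^{N-3}$.
\end{proof}

\appendix
\section{Three elementary estimates}

\subsection*{The attractive measure}
\begin{proof}[Proof of Lemma~\ref{lem:mua}]
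Let $U_1,U_2,U_3$ be independent, with a common smooth log-concave density that is positive exactly on $(0,1)$. For $0<\sigma<1$ put $\theta_i=\sigma^{U_i}$. The ratio $\E\min(\theta_1,\theta_2)^s/\E\theta_1^s$ is continuous in $\sigma$, is at least $\sigma^s$, and tends to one as $\sigma\to1$. It is at most $(\E\theta_1^{s/2})^2/\E\theta_1^s$. For each $h>0$, the Cauchy--Schwarz inequality on $\{U_1<h\}$ shows that the upper limit of this quotient as $\sigma\to0$ is at most $\mathbb P(U_1<h)$. So the ratio tends to zero. Choose $\sigma$ for which it equals $\vartheta/\Lambda$, and let $\mua$ be the multiple of the law of $\theta$ with $\int\theta_1^s\,d\mua=\Lambda$.

Let $\omega$ be the density of $\theta_2/\theta_1$ under $\theta_1^s\,d\mua$. It is smooth, and positive exactly on $(\sigma,1/\sigma)$. Convolution preserves log-concavity, so $\log\omega(q)$ is concave in $\log q$. Hence $\omega$ is nondecreasing on $[0,\tau]$ for some $\tau\in(\sigma,2\sigma)$ with $\tau<1$. From $\varphi(r)=\int\min(1,q/r)^s\omega(q)\,dq$ we obtain
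\[
 \varphi'(r)=-\frac s{r^{1+s}}\int_0^rq^s\omega(q)\,dq,\qquad
 \varphi''(r)+\frac{1+s}r\varphi'(r)=-\frac{s\,\omega(r)}r .
\]
This gives the second inequality in \eqref{eq:phi}. For $r\le\tau$ we have $(1+s)\int_0^rq^s\omega\le r^{1+s}\omega(r)$, which gives the first.
\end{proof}

\subsection*{Integrability of the chords}
\begin{lemma}\label{lem:chord}
Let $K\in\cK$ and $1/2\le|\theta|\le2$. For every $0<s'<1$, the integral of $\ell(\cdot,\theta)^{-s'}$ over the curve $\partial K\cap\{\bar x=1\}$ is bounded by a constant depending only on $s'$.
\end{lemma}
\begin{proof}
We may assume that $\theta\notin\pm K$. Two planes containing $\theta$ support $K$. Choose a point $q_1$, $q_2$ of the curve in each. It suffices to show that $\ell(x,\theta)\ge c\min_j|x-q_j|$, and we may assume that $\ell$ is small.

If $x$ lies in one of these planes, the chord projects radially onto the whole segment of contact, which contains $q_j$. Otherwise the other end of the chord projects to a point $y$ of the curve with $|x-y|\le C\ell$. Each of the two arcs joining $x$ and $y$ contains one of the $q_j$. The curve is convex, with inner and outer radii of order one. So the shorter arc has length at most $C|x-y|$.
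\end{proof}

\subsection*{The axial curvature at an edge}
\begin{lemma}\label{lem:edge}
Let $K,\lambda$ be as in Proposition~\ref{prop:cone}. If $y\in\partial K$, $y_1=1$ and $y_2,y_3\le C\eps$, then $H^1(y)\le C_*$, with $C_*$ independent of $\Lambda$ and $\eps$.
\end{lemma}
\begin{proof}
For an axial direction near $e_1$ write $\theta=y+\eps z$, where $z_1=0$. Under $\mup^1$ and $\mub^1$, the vector $z$ has bounded density and bounded support in the plane $\{z_1=0\}$. Let $\ell_0$ be the length of $\{u:y+u\eps z\in K\}$. For $0\le b\le1$ put $\theta'=by+z$. Then
\[
 y+t\theta=(1+t)\Big(y+\frac{t}{1+t}\,\eps z\Big),\qquad
 y+t\theta'=(1+bt)\Big(y+\frac t{\eps(1+bt)}\,\eps z\Big).
\]
The first identity gives $\ell(y,\theta)\ge c\min\{1,\ell_0\}$. The second gives $\ell(y,\theta')\le C\eps\ell_0$ when $\ell_0\le1$. Thus
\[
 \ell(y,\theta)^{-s}\le C+C\eps^s\ell(y,\theta')^{-s}.
\]
Average over $z$ and $b$. The vector $\theta'$ has bounded density and bounded support in $\R^3$, and $\ell(y,\cdot)^{-s}$ is homogeneous of degree $s$. Therefore $H^1(y)\le C+C\eps^sH_0(y)/m_0$. Since $H_0(y)\le f(y)\le2\Lambda$ and $m_0=82\Lambda\eps^s/\beta_1$, the lemma follows.
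\end{proof}

\section*{AI methodology}
The arguments and the text were produced by an AI system, Claude, starting from~\cite{Pal}. No step relies on numerical computation. The proofs have not been checked by a human referee.

\end{document}
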